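\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{Example}[thm]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cl}{cl}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\git}{/\!\!/}
\numberwithin{equation}{section}

\begin{document}

\title[Boutot's theorem in positive characteristic]{On Boutot's theorem for reductive groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Grauert--Riemenschneider theorem over quotients by reductive groups, in every dimension and every positive characteristic. Let a connected reductive group $G$ act on a smooth affine variety $V$ whose coordinate ring has no higher $G$-cohomology. We show that the structure sheaf of any resolution of $V\git G$ has no higher direct images. The same holds if $V$ has rational singularities, provided that $V$ has an equivariant resolution or that the general fibre of the quotient map is an orbit. The group need not be linearly reductive. It follows that Hashimoto's strongly $F$-regular invariant rings, and the moduli spaces of semistable vector bundles on curves, satisfy Grauert--Riemenschneider vanishing.
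\end{abstract}

\maketitle

\section{Introduction}

A resolution $\pi\colon Y\to X$ of a complex variety satisfies $R^i\pi_*\omega_Y=0$ for $i>0$, by the theorem of Grauert and Riemenschneider. In positive characteristic this can fail, even over terminal singularities \cite{Tot,BBK}, and one would like to know over which singularities it survives. Much is known in dimension three. The vanishing holds over klt threefolds if $p>5$ \cite{ABL,HW,BK}, and over all Cohen--Macaulay threefolds of klt type \cite{BKR}. Arvidsson \cite{Arv} proved it over log canonical threefolds, for $p>5$ when there is no zero-dimensional lc centre and for $p\gg0$ when the coefficients are standard. Kawakami \cite{Kaw} treated $F$-pure threefolds with $p>5$.\\

These arguments use the geometry of surfaces or the minimal model program for threefolds, or else they control a single cohomological degree. In arbitrary dimension the basic result is that of Chatzistamatiou and R\"ulling \cite{CR11,CR15}, in which $X$ itself is regular. In this note we treat quotient singularities. Over the complex numbers they are governed by the following theorem.

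\begin{thm}[Boutot \cite{Bou}]\label{boutot}
If a reductive group $G$ acts on a complex affine variety $V$ with rational singularities, then $V\git G$ has rational singularities.
\end{thm}

Boutot's proof rests on the Reynolds operator and on Grauert--Riemenschneider vanishing. Neither is available in characteristic $p$, where the only connected linearly reductive groups are the tori, and the statement is false without a further assumption (Example \ref{wild}). The assumption we make is that $H^i(G,k[V])=0$ for $i>0$. It is automatic in characteristic zero, and in characteristic $p$ it holds whenever $k[V]$ has a good filtration. Let us call a resolution \emph{acyclic} if its structure sheaf has no higher direct images. Our main result is the following.

\begin{thm}[Theorem \ref{main}]\label{intromain}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let a connected reductive group $G$ act on a normal affine variety $V$ over $k$ with $H^i(G,k[V])=0$ for all $i>0$. Assume that $V$ has an acyclic resolution $\mu$, and that
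\begin{enumerate}
\item $\mu$ is $G$-equivariant (for instance, $V$ is smooth), or
\item the general fibre of $V\to V\git G$ is a single orbit.
\end{enumerate}
Then every resolution $\pi\colon Y\to V\git G$ is acyclic. If $V\git G$ is Cohen--Macaulay, then also $R^i\pi_*\omega_Y=0$ for all $i>0$.
\end{thm}

The closest earlier result is due to Hashimoto \cite{Has}: if $V$ is a representation and $k[V]$ has a good filtration, then $V\git G$ is strongly $F$-regular. This implies that $V\git G$ is Cohen--Macaulay and pseudo-rational \cite{Smi}, but it does not determine $R^i\pi_*\sO_Y$ in intermediate degrees. Theorem \ref{intromain} does.

\begin{thm}[Corollaries \ref{reps} and \ref{bundles}]
Let $X$ be one of the following varieties, in any positive characteristic:
\begin{itemize}
\item the quotient $V\git G$ of a representation such that $k[V]$ has a good filtration, for instance a moduli space of semisimple representations of a quiver;
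\item a moduli space of semistable vector bundles on a curve of genus at least two.
\end{itemize}
Then every resolution $\pi\colon Y\to X$ satisfies $R\pi_*\sO_Y=\sO_X$ and $R\pi_*\omega_Y=\omega_X$.
\end{thm}

Since we use no slice theorem to prove Theorem \ref{intromain}, it also applies to non-linear actions at bad primes, such as those defining character varieties (Corollary \ref{characters}). The singular case gives a statement about invariants of maximal unipotent subgroups (Corollary \ref{unipotent}). Our results fall short of the general problem, whether \emph{every} strongly $F$-regular singularity satisfies Grauert--Riemenschneider vanishing. We do not settle it; see Remark \ref{open}.\\

The proof compares a class $h\in H^i(Y,\sO_Y)$ with its pull-back to the stack $[Z/G]$, where $Z$ is an equivariant modification of $V$ that maps to $Y$. On the one hand, $Z$ can be chosen so that the pull-back is zero. We cannot take $Z$ smooth, so we need a form of the theorem of Chatzistamatiou and R\"ulling for singular modifications (Proposition \ref{birational}). As in \cite{CR11}, we let the Hodge class of the diagonal act on cohomology, but we dispose of its exceptional part by means of logarithmic forms. On the other hand, the pull-back is injective. Indeed, the finite generation theorem of Touz\'e and van der Kallen \cite{TvdK} shows that the structure sheaf of $[Z/G]$ pushes forward to a perfect complex of rank one on $Y$, and the trace of this complex takes the place of the Reynolds operator. Traces of perfect complexes were used to produce such splittings in characteristic zero by Ma and Schwede \cite{MS}.

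\section{Preliminaries}

We work over an algebraically closed field $k$ of characteristic $p>0$. A \emph{variety} is an integral quasi-projective $k$-scheme. A \emph{modification} is a projective birational morphism of varieties, and a \emph{resolution} is a modification with smooth source.

\begin{definition}
A resolution $\pi\colon Y\to X$ of a normal variety is \emph{acyclic} if $R^i\pi_*\sO_Y=0$ for all $i>0$.
\end{definition}

\begin{remark}\label{duality}
If $\pi$ is acyclic and $X$ is Cohen--Macaulay, then Grothendieck duality turns $R\pi_*\sO_Y=\sO_X$ into $R\pi_*\omega_Y=\omega_X$.
\end{remark}

Throughout, $G$ is a connected reductive group and $H^i(G,-)$ is its rational cohomology. For a $G$-variety $Z$ and an equivariant quasi-coherent sheaf $\mathcal F$ we write $H^i_G(Z,\mathcal F)$ for the cohomology of $\mathcal F$ on $[Z/G]$. There is a spectral sequence
\begin{equation}\label{HS}
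H^a(G,H^b(Z,\mathcal F))\Rightarrow H^{a+b}_G(Z,\mathcal F).
\end{equation}
As $G$ is smooth, its actions lift to normalizations. Every normal $G$-variety has an equivariant projective compactification \cite{Sum}.

A \emph{good filtration} of a $G$-module is an exhaustive ascending filtration whose quotients are dual Weyl modules. A module with a good filtration has no higher cohomology, and the tensor product of two such modules has a good filtration \cite[II.4.16, II.4.21]{Jan}.

\begin{thm}[Touz\'e--van der Kallen \cite{TvdK}]\label{cfg}
Let $G$ act on a finitely generated commutative $k$-algebra $A$. Then $H^*(G,A)$ is a finitely generated $k$-algebra. If $M$ is a finitely generated $A$-module with a compatible $G$-action, then $H^*(G,M)=\bigoplus_iH^i(G,M)$ is a finitely generated $H^*(G,A)$-module.
\end{thm}

The second assertion follows from the first, applied to the square-zero extension $A\oplus M$.

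\begin{lem}\label{tower}
Let $E(0)\to E(1)\to\dots\to E(m)$ be morphisms of first quadrant spectral sequences with abutments $H^*(0),\dots,H^*(m)$. Suppose that each morphism is zero on $E_2^{a,b}$ for all $b>0$. If $0<i\le m$ and $E_2^{i,0}(m)=0$, then $H^i(0)\to H^i(m)$ is zero.
\end{lem}

\begin{proof}
For $a<i$, each morphism sends $F^aH^i$ into $F^{a+1}H^i$. Hence the image of $H^i(0)$ lies in $F^iH^i(m)$, which is a quotient of $E_2^{i,0}(m)$.
\end{proof}

\begin{lem}\label{flatten}
Let $W\to S$ be a surjective projective morphism of varieties with $S$ normal, flat over a dense open subset $S^\circ$. There is a modification $B\to S$, an isomorphism over $S^\circ$, such that $B$ is normal and the reduced irreducible component $W_B$ of $W\times_SB$ dominating $B$ is flat over $B$. If $W\to S$ is $G$-equivariant and $S^\circ$ is $G$-stable, then $B\to S$ can be chosen equivariant.
\end{lem}

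\begin{proof}
The flat family over $S^\circ$ is a section $S^\circ\to\operatorname{Hilb}_{W/S}$. Let $B$ be the normalization of the closure of its image. The universal family over $B$ is flat with integral generic fibre, so it is integral and equal to $W_B$. In the equivariant case $G$ acts on $\operatorname{Hilb}_{W/S}$ and preserves the image of the section.
\end{proof}

Let $f\colon W\to B$ be a flat and generically smooth morphism of varieties, of relative dimension $d$. The complex $f^!\sO_B$ lies in degrees $\geq -d$, and its formation commutes with base change \cite[Duality for Schemes]{Stacks}. We put $\omega_{W/B}=\mathcal H^{-d}(f^!\sO_B)$, so that there is a natural map $\omega_{W/B}[d]\to f^!\sO_B$. The generic stalk of $\omega_{W/B}$ is $\Omega^d_{k(W)/k(B)}$.

\begin{lem}\label{forms}
In this situation assume that $B$ is normal. Then $\omega_{W/B}$ is torsion-free. Let $a_1,\dots,a_d$ and $z\neq0$ be regular functions on an open subset of $W$, and suppose that no component of the zero locus of $z$ dominates $B$. Then the relative forms
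\[
da_1\wedge\dots\wedge da_d\qquad\text{and}\qquad \frac{dz}{z}\wedge da_2\wedge\dots\wedge da_d
\]
are sections of $\omega_{W/B}$ over that open subset.
\end{lem}

\begin{proof}
Let $T\subset W$ be the preimage of the singular locus of $B$. Locally near a singular point of $B$, the ideal of the singular locus contains a regular sequence $b_1,b_2$. By base change, $f^!\sO_B\otimes^L_{\sO_B}\sO_B/(b_1^n,b_2^n)$ lies in degrees $\ge-d$ for all $n$. Therefore the local cohomology of $f^!\sO_B$ along $b_1=b_2=0$ lies in degrees $\geq 2-d$, and so does its local cohomology along the smaller subset $T$. It follows that $\mathcal H^0_T(\omega_{W/B})=\mathcal H^1_T(\omega_{W/B})=0$. We may thus assume that $B$ is smooth.

Now $\omega_{W/B}=\omega_W\otimes f^*\omega_B^{-1}$ is torsion-free, and $\omega_W$ contains the push-forward of the canonical sheaf of the normalization $W^\nu$. Let $\eta$ be one of the two forms and let $\theta$ be a local generator of $\omega_B$. It is enough to show that $\eta\wedge f^*\theta$ has no pole along a prime divisor $E\subset W^\nu$. This is clear unless $\eta$ is the second form and $z$ vanishes on $E$. In that case $E$ does not dominate $B$, so it dominates a divisor of $B$, since the fibres of $f$ have dimension $d$. Let $t$ be a local equation of this divisor. Near its generic point we may write $\theta=dt\wedge\theta'$ with $\theta'$ regular. The form $\frac{dz}{z}\wedge\frac{dt}{t}$ has at most a simple pole along $E$, and $t$ vanishes on $E$. Hence $\frac{dz}{z}\wedge dt$ is regular along $E$, and so is $\eta\wedge f^*\theta$.
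\end{proof}

\begin{lem}\label{trace}
Let $\psi\colon\mathcal Z\to S$ be a morphism to a variety from a variety or from a quotient stack $[Z/G]$. If $R\psi_*\sO_{\mathcal Z}$ is a perfect complex of rank one, then $H^i(S,\sO_S)\to H^i(\mathcal Z,\sO_{\mathcal Z})$ is injective for all $i$.
\end{lem}

\begin{proof}
The complex $\sA=R\psi_*\sO_{\mathcal Z}$ is a unital algebra in the derived category of $S$. Its multiplication and the trace of a perfect complex give maps
\[
\sO_S\longrightarrow\sA\longrightarrow R\mathcal{H}om(\sA,\sA)\longrightarrow\sO_S .
\]
The composite is the trace of the identity of $\sA$, which is the rank of $\sA$. So $\sO_S\to\sA$ splits.
\end{proof}

\section{A birational vanishing theorem}

A singular modification of a smooth variety may well have higher direct images. We show that they die on a further modification, which we can control. If resolutions are known to exist in a suitably strong form, this follows from \cite{CR11}.

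\begin{prop}\label{birational}
Let $V$ be a smooth variety. Let $\rho\colon V'\to V$ be a modification with $V'$ normal, which is an isomorphism over a dense open subset $U$. Then there is a modification $\beta\colon B\to V'$ with $B$ normal, which is an isomorphism over $\rho^{-1}(U)$, such that
\[
R^i\rho_*\sO_{V'}\longrightarrow R^i(\rho\beta)_*\sO_B
\]
is zero for all $i>0$. If $\rho$ is $G$-equivariant and $U$ is $G$-stable, then $\beta$ can be chosen equivariant.
\end{prop}

\begin{proof}
Let $d=\dim V$, which we may assume to be positive.\\

\emph{Step 1: construction of $B$.} Choose a projective compactification $\overline{V'}$ of $V'$, equivariant in the equivariant case. The diagonal $\delta$ of $V'$ and the fibre product $V'\times_VV'\supset\delta$ are proper over the second factor, so they are closed subschemes of $\overline{V'}\times V'$. Let $W_0$ be the blow-up of the product of their ideals, and consider the second projection $W_0\to V'$. Over $\rho^{-1}(U)$ the two subschemes are one and the same section, contained in the smooth locus of the projection. Thus $W_0\to V'$ is flat over $\rho^{-1}(U)$. Let $\beta\colon B\to V'$ be given by Lemma \ref{flatten}.

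Let $W$ be the open part of $(W_0)_B$ lying over $V'\subset\overline{V'}$. It is a modification of $V'\times B$, with projections
\[
g\colon W\to V'\qquad\text{and}\qquad f\colon W\to B,
\]
and $f$ is flat and generically smooth of relative dimension $d$. The subschemes $\delta$ and $V'\times_VV'$ pull back to effective Cartier divisors $F_h\leq F$ on $W$. They have two properties:
\begin{enumerate}
\item[(i)] the morphisms $g$ and $\beta f$ agree on the scheme $F_h$;
\item[(ii)] no component of the effective Cartier divisor $F_v=F-F_h$ dominates $B$.
\end{enumerate}

The vanishing to be proved is local on $V$. We shrink $V$, and restrict $V'$, $B$ and $W$ accordingly, so that $V$ is affine and has \'etale coordinates $x_1,\dots,x_d$. Fix $h\in H^i(V',\sO_{V'})$ with $i>0$. We must show that $\beta^*h=0$.\\

\emph{Step 2: a residue map.} On $V\times B$ put $v_j=x_j\otimes1-1\otimes x_j$. The graph $\Gamma\cong B$ of $\rho\beta$ is open and closed in the scheme $v_1=\dots=v_d=0$. Let $N\subset V\times B$ be the complement of the rest of this scheme. Replace $W$ by the preimage of $N$, and let $q\colon W\to N$ be the resulting modification. Then $F=q^{-1}(\Gamma)$ as schemes.

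All differentials below are relative to $B$. Thus $dv_j=dx_j$, and $dx=dx_1\wedge\dots\wedge dx_d$ generates $\omega_{N/B}$. The local cohomology of $\omega_{N/B}$ along $\Gamma$ sits in degree $d$. It is the free $\sO_B$-module on the fractions $dx/v_1^{n_1}\cdots v_d^{n_d}$ with all $n_j>0$. We compose the trace map of $q$ with the coefficient of $dx/v_1\cdots v_d$, and obtain $H^*(B,\sO_B)$-linear maps
\[
\lambda\colon H^{d+j}_F(W,\omega_{W/B})\xrightarrow{\ \Tr_q\ }H^{d+j}_\Gamma(N,\omega_{N/B})\longrightarrow H^j(B,\sO_B).
\]
Let $e\in H^d_\Gamma(N,\sO_N)$ be the class of $1/v_1\cdots v_d$. By Lemma \ref{forms}, $dx$ is a section of $\omega_{W/B}$, so we can define
\[
c=q^*e\cdot dx\in H^d_F(W,\omega_{W/B}).
\]
We claim that
\begin{equation}\label{first}
\lambda(c)=1\qquad\text{and}\qquad\lambda(g^*h\cdot c)=0.
\end{equation}
By the projection formula it suffices to prove that $\Tr_q(dx)=dx$ and that $\Tr_q(g^*h\cdot dx)=0$ in $H^i(N,\omega_{N/B})$. The first equality holds because $q$ is birational.

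For the second, factor $q$ as $W\to N'\to N$, where $N'\subset V'\times B$ is the preimage of $N$. The relative dualizing complex of $N'$ over $B$ is the pull-back of the dualizing complex $\omega^\bullet_{V'}$. Its lowest cohomology sheaf is torsion-free. Hence the trace of $W\to N'$ sends $dx$ to the pull-back of $dx\in H^0(V',\omega_{V'})$, since it does so generically. By the projection formula it sends $g^*h\cdot dx$ to the pull-back of $h\cdot dx\in H^{i-d}(V',\omega^\bullet_{V'})$. Finally, $N'\to N$ is a flat base change of $\rho$. So $\Tr_q(g^*h\cdot dx)$ is the pull-back of
\[
\Tr_\rho(h\cdot dx)\in H^i(V,\omega_V)=0.
\]
This proves \eqref{first}.\\

\emph{Step 3: the class $c$ comes from $F_h$.} Let $\sL^1$ be the $\sO_W$-submodule of $\Omega^1_{k(W)/k(B)}$ generated locally by the differentials of regular functions and by $dz/z$, where $z$ is a local equation of $F_v$. Let $\sL^m$ be the image of $\bigwedge^m\sL^1$ in $\Omega^m_{k(W)/k(B)}$. By (ii) and Lemma \ref{forms} we have $\sL^d\subset\omega_{W/B}$.

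Let $D$ be an effective Cartier divisor on $W$ with local equations $u$. The forms $du/u$ define a global section of $\sL^1(D)/\sL^1$. Write $\cl(D)\in H^1_D(W,\sL^1)$ for its image under the connecting map. These classes are additive in $D$ after enlarging supports, and $\cl(F_v)=0$ by the definition of $\sL^1$. Since $\sL^1(D)/\sL^1$ is an $\sO_D$-module, we also have
\begin{equation}\label{restrict}
a\cdot\cl(D)=0\quad\text{for every }a\in H^*(W,\sO_W)\text{ with }a|_D=0.
\end{equation}

Let $D_j$ be the divisor of $v_j$ on $W$. Its class is the product of $dx_j$ with the class of $1/v_j$ in $H^1_{D_j}(W,\sO_W)$. Hence $c$ is, up to sign, the image of
\[
\cl(D_1)\cdots\cl(D_d)\in H^d_F(W,\sL^d).
\]
The $v_j$ generate the ideal of $F$. So $D_j=F+D_j'$ for effective Cartier divisors $D'_j$ with $D_1'\cap\dots\cap D_d'=\emptyset$. As $\cl(F_v)=0$, we get
\[
\cl(D_j)=\cl(F_h)+\cl(D_j')\quad\text{in }H^1_{D_j}(W,\sL^1).
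\]
Expand the product. The term $\cl(D_1')\cdots\cl(D_d')$ has empty support and so vanishes. Every other term has $\cl(F_h)$ as a factor. Therefore $c$ is the image of $\cl(F_h)\cdot\gamma$ for some $\gamma\in H^{d-1}(W,\sL^{d-1})$.

By (i), the class $g^*h-f^*\beta^*h$ restricts to zero on $F_h$. So it annihilates $c$, by \eqref{restrict}. Together with \eqref{first} this gives
\[
0=\lambda(g^*h\cdot c)=\lambda(f^*\beta^*h\cdot c)=\pm\,\beta^*h\cdot\lambda(c)=\pm\,\beta^*h.\qedhere
\]
\end{proof}

\begin{cor}\label{kill}
Let $V$ be a normal affine variety with an acyclic resolution. For every modification $V'\to V$ there is a modification $V''\to V'$ such that $H^i(V',\sO_{V'})\to H^i(V'',\sO_{V''})$ is zero for all $i>0$.
\end{cor}

\begin{proof}
Let $\widetilde V\to V$ be an acyclic resolution, and let $Z_0$ be a normal modification dominating both $V'$ and $\widetilde V$. Applying Proposition \ref{birational} repeatedly over $\widetilde V$, we obtain normal modifications $Z_d\to\dots\to Z_0$, where $d=\dim V$. Write $\rho_j\colon Z_j\to\widetilde V$. The Leray spectral sequences
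\[
H^a(\widetilde V,R^b\rho_{j*}\sO_{Z_j})\Rightarrow H^{a+b}(Z_j,\sO_{Z_j})
\]
satisfy the assumptions of Lemma \ref{tower}, because $\rho_{j*}\sO_{Z_j}=\sO_{\widetilde V}$ has no higher cohomology. We may take $V''=Z_d$.
\end{proof}

\section{Existence of equivariant modifications killing cohomology}

The modification in Corollary \ref{kill} has no reason to respect a group action, since the resolution need not. We repair this by letting it move in the family of its translates.

\begin{prop}\label{equivariant}
Let $V$ be a normal affine $G$-variety with an acyclic resolution, not necessarily equivariant. For every equivariant modification $V'\to V$ with $V'$ normal there is an equivariant modification $\beta\colon B\to V'$ with $B$ normal such that $H^i(V',\sO_{V'})\to H^i(B,\sO_B)$ is zero for all $i>0$.
\end{prop}

\begin{proof}
Let $V''\to V'$ be as in Corollary \ref{kill}. It is the blow-up of a closed subscheme $C\subset V'$. Let $a\colon G\times V'\to V'$ be the action map. It is flat, and it is invariant for the action
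\[
g\cdot(\gamma,v)=(\gamma g^{-1},gv)
\]
of $G$ on $G\times V'$. Choose a projective compactification $\overline G$ of $G$ to which the right translations extend. The scheme-theoretic closure of $a^{-1}(C)$ in $\overline G\times V'$ is $G$-stable, so $G$ acts on its blow-up $\overline T$. The projection $\overline T\to V'$ is projective and equivariant, and it is flat over a $G$-stable dense open subset. Let $\beta\colon B\to V'$ be the equivariant modification given by Lemma \ref{flatten}.

Let $T$ be the open part of $\overline T_B$ lying over $G\subset\overline G$, and let $b\colon T\to G\times B$ be the natural modification. Since $T$ is flat over $B$ and $G\times B$ is smooth over $B$, the morphism $b$ has finite Tor-dimension. It is also projective and birational, so $Rb_*\sO_T$ is a perfect complex of rank one. By Lemma \ref{trace},
\begin{equation}\label{inj}
H^i(G\times B,\sO_{G\times B})\longrightarrow H^i(T,\sO_T)\quad\text{is injective.}
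\end{equation}

Let $a_B\colon G\times B\to B$ be the action map. As $\beta$ is equivariant, we have $\beta a_Bb=a(\mathrm{id}\times\beta)b$. This morphism $T\to V'$ factors through $V''$, because the preimage of $C$ in $T$ is a Cartier divisor. Hence $b^*a_B^*\beta^*h=0$ for all $h\in H^i(V',\sO_{V'})$ with $i>0$. By \eqref{inj} we get $a_B^*\beta^*h=0$. Restricting to $\{1\}\times B$ gives $\beta^*h=0$.
\end{proof}

\section{Vanishing theorems for quotient morphisms}

In this section $V$ is a normal affine $G$-variety such that
\begin{equation}\label{hyp}
H^i(G,k[V])=0\quad\text{for all }i>0.
\end{equation}
We put $R=k[V]^G$ and $X=V\git G=\Spec R$. This is a normal variety. We fix a resolution $\pi\colon Y\to X$.

\begin{definition}
An equivariant modification $\rho\colon Z\to V$ is \emph{adapted to $Y$} if
\begin{itemize}
\item $Z\to X$ factors through a $G$-invariant morphism $Z\to Y$, and
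\item $R^i\rho_*\sO_Z$ vanishes for $i>0$ over the preimage in $V$ of a dense open subset of $X$.
\end{itemize}
\end{definition}

The next proposition is our substitute for the Reynolds operator. Note that the rings of functions on invariant affine open subsets of $Z$ are not required to satisfy \eqref{hyp}. What matters is that $Z$ is proper over $V$.

\begin{prop}\label{injective}
If $Z\to V$ is adapted to $Y$, then $H^i(Y,\sO_Y)\to H^i_G(Z,\sO_Z)$ is injective for all $i$.
\end{prop}

\begin{proof}
Let $\psi\colon[Z/G]\to Y$ be the induced morphism and put $\sA=R\psi_*\sO_{[Z/G]}$. By Lemma \ref{trace} it is enough to show that $\sA$ is perfect of rank one.

Let $\Spec A\subset Y$ be an affine open subset, with preimage $Z_A\subset Z$. The cohomology sheaves of $\sA$ are quasi-coherent, and their modules of sections over $\Spec A$ are the $H^i_G(Z_A,\sO_Z)$. As $Z\to V$ is proper, so is $Z_A\to V\times\Spec A$. Hence
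\[
M=\bigoplus_bH^b(Z_A,\sO_Z)
\]
is a finitely generated module over $k[V]\otimes_kA$ with a compatible $G$-action, where $G$ acts trivially on $A$. By \eqref{hyp}, the algebra $H^*(G,k[V]\otimes_kA)$ is $R\otimes_kA$, placed in degree zero. Theorem \ref{cfg} shows that $H^*(G,M)$ is a finitely generated module over $R\otimes_kA$. The ring $R$ acts on $M$ through $\pi^*\colon R\to A$, so $H^*(G,M)$ is finitely generated over $A$. By \eqref{HS}, the same is true of $\bigoplus_iH^i_G(Z_A,\sO_Z)$. Thus $\sA$ is bounded and has coherent cohomology. Since $Y$ is smooth, $\sA$ is perfect.

Now choose $0\neq r\in R$ such that $\pi$ is an isomorphism over $\Spec R_r$ and the higher direct images of $\sO_Z$ vanish on $\Spec k[V]_r$. For $A=R_r$ we have $M=k[V]_r$, and $H^*(G,M)=R_r$ by \eqref{hyp}. So $\sA$ is generically isomorphic to $\sO_Y$ and has rank one.
\end{proof}

\begin{prop}[Killing classes I]\label{killI}
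Suppose that $V$ has an equivariant acyclic resolution $\widetilde V\to V$. Then there is a modification $Z\to V$ adapted to $Y$ such that $H^i(Y,\sO_Y)\to H^i_G(Z,\sO_Z)$ is zero for all $i>0$.
\end{prop}

\begin{proof}
Let $X^\circ\subset X$ be a dense open subset over which $\pi$ is an isomorphism, and let $U\subset\widetilde V$ be its preimage. Let $Z_0$ be the normalization of the closure of $U$ in $\widetilde V\times_XY$. It is an equivariant modification of $\widetilde V$, it is isomorphic to $\widetilde V$ over $U$, and it has an invariant morphism to $Y$.

Put $m=\dim Y$. Proposition \ref{birational} gives a tower $Z_m\to\dots\to Z_0$ of normal equivariant modifications $\rho_j\colon Z_j\to\widetilde V$. Each $\rho_j$ is an isomorphism over $U$, and each transition map is zero on $R^b\rho_{j*}\sO_{Z_j}$ for $b>0$. Consider the spectral sequences
\[
H^a_G(\widetilde V,R^b\rho_{j*}\sO_{Z_j})\Rightarrow H^{a+b}_G(Z_j,\sO_{Z_j}).
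\]
Since $\widetilde V\to V$ is acyclic, their bottom rows are $H^a_G(\widetilde V,\sO_{\widetilde V})=H^a(G,k[V])$, and these groups vanish for $a>0$. By Lemma \ref{tower}, $H^i_G(Z_0,\sO_{Z_0})\to H^i_G(Z_m,\sO_{Z_m})$ is zero for $0<i\le m$. Over $X^\circ$ the variety $Z=Z_m$ coincides with $\widetilde V$, so it is adapted to $Y$.
\end{proof}

\begin{prop}[Killing classes II]\label{killII}
Suppose that $V$ has an acyclic resolution and that the general fibre of $V\to X$ is a single orbit. Then there is a modification $Z\to V$ adapted to $Y$ such that $H^i(Y,\sO_Y)\to H^i_G(Z,\sO_Z)$ is zero for all $i>0$.
\end{prop}

\begin{proof}
Let $Z_0$ be the normalization of the component of $V\times_XY$ that dominates $V$, and put $m=\dim Y$. Proposition \ref{equivariant} gives a tower $Z_m\to\dots\to Z_0$ of normal equivariant modifications of $V$ whose transition maps are zero on $H^b(Z_j,\sO_{Z_j})$ for $b>0$. We have $H^0(Z_j,\sO_{Z_j})=k[V]$. By \eqref{hyp} and Lemma \ref{tower}, applied to the spectral sequences \eqref{HS}, the map $H^i_G(Z_0,\sO_{Z_0})\to H^i_G(Z_m,\sO_{Z_m})$ is zero for $0<i\le m$.

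It remains to see that $Z=Z_m$ is adapted to $Y$. The largest open subset $V^\circ\subset V$ over which $Z\to V$ is an isomorphism is dense and $G$-stable. A general fibre of $V\to X$ meets $V^\circ$, and being an orbit it is contained in $V^\circ$. So $V^\circ$ contains the preimage of a dense open subset of $X$.
\end{proof}

\section{Main Theorems}

\begin{thm}\label{main}
Let a connected reductive group $G$ act on a normal affine variety $V$ with $H^i(G,k[V])=0$ for all $i>0$, and put $X=V\git G$. Assume that $V$ has an acyclic resolution $\mu$, and that either $\mu$ is equivariant or the general fibre of $V\to X$ is a single orbit. Then $R\pi_*\sO_Y=\sO_X$ for every resolution $\pi\colon Y\to X$. If $X$ is Cohen--Macaulay, then also $R\pi_*\omega_Y=\omega_X$.
\end{thm}

\begin{proof}
Choose $Z$ as in Proposition \ref{killI} or Proposition \ref{killII}. For $i>0$ the map $H^i(Y,\sO_Y)\to H^i_G(Z,\sO_Z)$ is zero, and by Proposition \ref{injective} it is injective. Hence $H^i(Y,\sO_Y)=0$. As $X$ is affine and normal, this gives the first assertion. The second follows from Remark \ref{duality}.
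\end{proof}

Recall Hashimoto's theorem \cite{Has}: if $V$ is a finite-dimensional representation of $G$ and $k[V]$ has a good filtration, then $k[V]^G$ is strongly $F$-regular, and in particular Cohen--Macaulay.

\begin{cor}\label{reps}
Let $V$ be a representation of $G$ such that $k[V]$ has a good filtration, and let $X$ be a variety \'etale over $V\git G$. Then every resolution $\pi\colon Y\to X$ satisfies $R\pi_*\sO_Y=\sO_X$ and $R\pi_*\omega_Y=\omega_X$.
\end{cor}

\begin{proof}
We may assume that $X$ is affine. The scheme $V_X=V\times_{V\git G}X$ is smooth and affine. Group cohomology commutes with flat base change over the ring of invariants. Hence $k[V_X]^G=k[X]$ and $H^i(G,k[V_X])=0$ for $i>0$. Since $G$ and $X$ are connected, so is $V_X$. Finally, $X$ is Cohen--Macaulay by Hashimoto's theorem. We conclude by applying Theorem \ref{main} to $V_X$.
\end{proof}

The assumption holds for the space of representations of any quiver with a fixed dimension vector, under the action of the corresponding product of general linear groups \cite{Don}. In particular it holds for tuples of square matrices under simultaneous conjugation.

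\begin{cor}\label{bundles}
Let $M$ be the moduli space of semistable vector bundles of fixed rank and degree on a smooth projective curve of genus at least two. Every resolution $\pi\colon Y\to M$ satisfies $R\pi_*\sO_Y=\sO_M$ and $R\pi_*\omega_Y=\omega_M$.
\end{cor}

\begin{proof}
Let $E$ be a polystable bundle. By \cite{BM}, the point $[E]\in M$ has an \'etale neighbourhood which is also \'etale over $\operatorname{Ext}^1(E,E)\git\operatorname{Aut}(E)$. Here $\operatorname{Aut}(E)$ is a product of general linear groups, and $\operatorname{Ext}^1(E,E)$ is a space of quiver representations. The assertion is \'etale local on $M$, so it follows from Corollary \ref{reps}.
\end{proof}

\begin{cor}\label{characters}
Let $G$ act on $G^n$ by simultaneous conjugation. In every characteristic, every resolution of the character variety $G^n\git G$ is acyclic.
\end{cor}

\begin{proof}
The $G\times G$-module $k[G]$ has a filtration whose quotients are external tensor products of dual Weyl modules \cite[II.4.20]{Jan}. Since good filtrations are preserved by tensor products, $k[G^n]$ has a good filtration for the conjugation action. So Theorem \ref{main} applies to the smooth variety $G^n$.
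\end{proof}

\begin{cor}\label{unipotent}
Let $G$ be semisimple and simply connected, and let $U\subset G$ be a maximal unipotent subgroup. Let $V$ be a smooth affine $G$-variety such that $k[V]$ has a good filtration. Then every resolution of $\Spec k[V]^U$ is acyclic.
\end{cor}

\begin{proof}
Let $L_1,\dots,L_r$ be the globally generated line bundles on the flag variety of $G$ given by the fundamental weights, and let $\widetilde A$ be the total space of $\bigoplus_jL_j^{-1}$. It contains $G/U$ as an open subset. Its ring of functions is $k[G/U]$, the direct sum of all dual Weyl modules. The morphism $\widetilde A\to A=\Spec k[G/U]$ is an equivariant resolution, and it is acyclic by Kempf's vanishing theorem \cite[II.4.5]{Jan}. Thus $V\times A$ has an equivariant acyclic resolution, and its coordinate ring has a good filtration. Since $k[V\times A]^G=k[V]^U$, Theorem \ref{main} applies.
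\end{proof}

\begin{Example}\label{wild}
The assumption on $H^i(G,k[V])$ cannot be dropped, even for smooth $V$ and $G=\mathrm{GL}_n$. There are actions of $\Gamma=\mathbb Z/p$ on smooth affine surfaces $S$ for which $S/\Gamma$ has a non-rational singularity; see \cite{Art} for $p=2$. Embed $\Gamma$ in $G=\mathrm{GL}_n$ and put $V=(G\times S)/\Gamma$. Then $V$ is a smooth affine $G$-variety with $V\git G=S/\Gamma$, and no resolution of $V\git G$ is acyclic.
\end{Example}

\begin{remark}\label{open}
Strong $F$-regularity enters our arguments only through the Cohen--Macaulay property. The splitting in Proposition \ref{injective} is a trace, and for that reason it exists on the resolution $Y$ itself. A Frobenius splitting of $X$ generally acquires poles along the exceptional divisors of $Y$, so it cannot play the same role. We do not know whether the resolutions of an arbitrary strongly $F$-regular variety are acyclic.
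\end{remark}

\end{document}
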